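\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fX}{\mathfrak X}
\newcommand{\Kb}{\overline{K}_0}
\newcommand{\hb}{\overline h}
\newcommand{\hh}{\widehat h}
\DeclareMathOperator{\NS}{NS}
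\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}

\title{Uniform boundedness for automorphisms of K3 surfaces\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be the function field of a curve in characteristic zero, and let $f$ be an automorphism of positive entropy of a nonisotrivial K3 surface over $K$. We prove that, away from the finitely many periodic curves, the number of $K$-rational periodic points of $f$ is bounded in terms of the degree of $f$ and the gonality of the curve. The canonical heights of the other rational points off these curves satisfy a lower bound of Lang--Silverman type.
\end{abstract}

\section{Introduction}

The uniform boundedness conjecture of Morton and Silverman \cite{MS} predicts that the number of rational preperiodic points of an endomorphism of $\PP^n$ over a number field is bounded in terms of $n$ and the degrees of the map and the field. The same question arises for invertible systems with a canonical height. The basic examples are H\'enon maps \cite{Ing} and automorphisms of K3 surfaces. For the latter, Silverman \cite{Sil} and Kawaguchi \cite{Kaw} constructed canonical heights and proved finiteness for each single automorphism over a number field, and Hutz \cite{Hut} carried out a search for rational cycles.

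Over function fields, bounds in terms of the gonality were proved by Doyle and Poonen for $z^d+c$ \cite{DP}, and by Looper and Yap for torsion on abelian varieties in characteristic zero \cite{LY}. Gao and Gu gave a second proof of the latter theorem \cite{GG}. It applies to the Kummer examples, which come from abelian surfaces. We know of no earlier uniform bound for other K3 surfaces. In this article we treat all of them.

Let $k$ be a field of characteristic zero, let $B/k$ be a smooth projective geometrically integral curve, and put $K=k(B)$. Let $X/K$ be a K3 surface with an ample line bundle $H$. We call $X$ \emph{nonisotrivial} if $X_{\overline K}$ cannot be defined over $\overline k$. The polarized surface defines a map from $B$ to the Baily--Borel compactification of its moduli space. The \emph{Hodge height} $h(X)$ is the degree of the pullback of the Hodge bundle.

An automorphism $f$ of $X$ is \emph{loxodromic}, or of positive entropy, if $f^*$ has spectral radius $\lambda>1$ on $\NS(X_{\overline K})_\R$. Let $L^\pm$ be the components of $H$ in the eigenlines for $\lambda^{\pm1}$. The \emph{canonical height} is
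\[
\hh=\hh^++\hh^-,\qquad \hh^\pm(x)=\lim_{m\to\infty}\lambda^{-m}h_{L^\pm}(f^{\pm m}x).
\]
We write $Z_f$ for the union of the periodic curves of $f$ over $\overline K$. It is a finite union of smooth rational curves.

\begin{theorem}\label{thm:main}
Fix integers $\Delta,\gamma\ge1$. There are constants $N(\Delta,\gamma)$ and $c(\Delta,\gamma)>0$ for which the following holds. Suppose that $B$ has geometric gonality at most $\gamma$. Let $X/K$ be a nonisotrivial K3 surface, let $H$ be ample on $X$, and let $f$ be a loxodromic automorphism of $X$ with $H\cdot f^*H\le\Delta$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item At most $N(\Delta,\gamma)$ points of $X(K)\setminus Z_f$ are periodic.
\item Every nonperiodic $x\in X(K)\setminus Z_f$ satisfies $\hh(x)\ge c(\Delta,\gamma)\,h(X)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
In Theorem \ref{thm:main}, the number of periodic points off $Z_f$ of degree at most $d$ over $K$ is bounded in terms of $\Delta$, $\gamma$ and $d$. The same is true when $X$ is a nonisotrivial Enriques surface.
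\end{corollary}

No condition is imposed on the places of bad reduction. The curves in $Z_f$ are removed because an iterate of $f$ may fix one of them pointwise. Constant surfaces must be excluded, since over $\C$ a loxodromic automorphism has Zariski dense periodic points. A projective surface with a loxodromic automorphism is birational to an abelian, K3, Enriques or rational surface \cite{Can}. We do not treat rational surfaces or number fields, and our constants are not effective.

\subsection{Methods of proof}
We show that many rational points of small height must satisfy a common first order differential equation, and then that $f$ preserves no such equation.

Start from a sequence of counterexamples whose Hodge heights are comparable to integers $h_j$. Sequences of rational functions $a_j\in\C(t)$ of degree $O(h_j)$, taken modulo an ultrafilter, form a field $\F_0$. It carries the derivation $\partial=d/dt$ and the height $\hb(a)=\lim\deg(a_j)/h_j$. A point $y$ of a variety $V/\F_0$ has a jet $\nabla y=(y,\partial y)$ in an affine bundle $JV\to V$. The first step holds in every dimension.

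\begin{theorem}\label{thm:jets}
Let $V/\F_0$ be a geometrically integral affine variety of positive dimension. Suppose that $V$ carries two bounded pluricanonical forms (Definition \ref{def:bounded}) whose ratio is an element $r\in\F_0$ with $\hb(r)>0$. If $\Pi\subset V(\F_0)$ is small (Definition \ref{def:small}), then $\nabla\Pi$ is not Zariski dense in $JV$.
\end{theorem}

The proof compares two estimates for the degree of a sheaf of $1$-forms along a section. If the jets are dense, the variational method of Szpiro--Ullmo--Zhang \cite{SUZ} and Yuan \cite{Yuan}, applied on $JV$, bounds this degree from above. Logarithmic forms bound it from below, with a bounded loss at each bad place. Few places are deeply degenerate, and at the others the rationality of the section removes the loss. Dividing the places in this way goes back to Hindry and Silverman \cite{HS}.

Lifting sections to their tangent directions is the method of Grauert \cite{Gra} and Bogomolov \cite{Bog}, and we use the language of \cite{Bui}. Ultralimits, and the use of Weil restriction to obtain dependence on the gonality, appear in \cite{LY}. Our $\F_0$ is an ultraproduct of globally valued fields, a tool used for other uniformity questions in \cite{Hul,LLY}.

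For the second step, an invariant equation produces either a connection or a web on the K3 surface. A connection forces isotriviality. A web forces a Kummer example, which we exclude by monodromy. For invariant foliations the passage to Kummer examples is due to Cantat and Favre \cite{CF}. We use Ricci-flat orbifold metrics, as Filip and Tosatti \cite{FT} do in another characterization of these examples.

\subsection*{Outline}
Section \ref{sec:heights} constructs $\F_0$ and proves a uniform form of Siu's inequality. Section \ref{sec:small} proves the upper bound. Section \ref{sec:gap} proves the lower bound and Theorem \ref{thm:jets}. Section \ref{sec:K3} collects what we need about K3 surfaces, and Section \ref{sec:invariant} rules out invariant differential equations. Section \ref{sec:proof} deduces Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\section{Heights and ultralimits}\label{sec:heights}

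Put $K_0=\C(t)$ and extend $\partial=d/dt$ to $\Kb$. From now on heights are normalized relative to $K_0$. Thus a point $x\in\PP^N(\C(B))$ has height $h(x)=\deg x^*\cO(1)/[\C(B):K_0]$, and $h(a)=h(1:a)$.

\begin{lemma}\label{lem:quasifinite}
Let $\varphi_1,\varphi_2$ be morphisms from a complex variety $T$ to projective spaces, with $\varphi_2$ quasi-finite. There is a constant $C$ such that $h(\varphi_1(\tau))\le Ch(\varphi_2(\tau))$ for all $\tau\in T(\Kb)$.
\end{lemma}

\begin{proof}
By Noetherian induction it suffices to treat a dense open subset of an irreducible $T$. On a projective model where both maps are regular, $\varphi_2^*\cO(1)$ is big. So $\varphi_2^*\cO(C)\otimes\varphi_1^*\cO(-1)$ has a nonzero section for some $C$, and the inequality holds off its zero locus.
\end{proof}

Fix positive integers $h_j$ and a nonprincipal ultrafilter $\cU$ on the indices $j$. Limits in $j$ and the words ``almost all $j$'' refer to $\cU$. Let $\F$ be the subfield of the ultrapower of $\Kb$ consisting of the sequences $(a_j)$ for which $[K_0(a_j):K_0]$ and $h(a_j)/h_j$ have finite limits. Let $\F_0\subset\F$ be given by the sequences in $K_0$, and put $\hb(a)=\lim h(a_j)/h_j$. The heights of the roots and of the coefficients of a monic polynomial bound each other, so $\F$ is an algebraic closure of $\F_0$. Since $h(\partial a)\le2h(a)$ on $K_0$, the derivation $\partial$ acts termwise on $\F_0$, and hence on $\F$.

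If $R\subset\F$ is a finitely generated $\C$-algebra, a choice of representatives for its generators gives homomorphisms $R\to\Kb$ for almost all $j$. Each nonzero element of $R$ has nonzero image for almost all $j$. By spreading out, a variety, morphism or sheaf $Y$ over $\F$ therefore has \emph{terms} $Y_j$ over $\Kb$, and a constructible property holds for $Y$ exactly when it holds for almost all $Y_j$. Objects over $\F_0$ have terms over $K_0$.

\subsection{Intersection numbers}
Let $Y/\F_0$ be a geometrically integral affine variety of dimension $n\ge1$. A \emph{system} $A$ on $Y$ is a rational map $\psi:Y\dashrightarrow\PP^N$ over $\F_0$. For $y\in Y(\F_0)$ in its domain, put
\[
\hb_A(y)=\lim h(\psi_j(y_j))/h_j .
\]
We add systems by the Segre product, and we call their formal positive rational multiples \emph{$\Q$-systems}. Write $O$ for the system given by a fixed affine embedding of $Y$, and $F$ for the constant system $(1:t^{h_j})_j$. Then $\hb_F=1$.

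Given finitely many systems, choose a smooth projective complex variety $\cY_j\to\PP^1$ with generic fiber birational to $Y_j$, on which all their terms are morphisms. We may assume that it contains the smooth points of $Y_j$ where these terms are regular. Each system $A$ gives a base point free class $A_j$ on $\cY_j$. Write $(A_1\cdots A_n)$ for the intersection number on the generic fiber, which is the same for almost all $j$, and put
\[
[A_0\cdots A_n]=\lim (A_{0,j}\cdots A_{n,j})/h_j .
\]
These numbers are nonnegative and multilinear. Moreover $[FA_1\cdots A_n]=(A_1\cdots A_n)$, and products containing $F^2$ vanish.

For every system $A$ there are $d,C$ such that $dO_j+CF_j-A_j$ is effective, as one sees by writing $\psi$ with polynomials and clearing denominators. Also $O_j^{n+1}$ is the height of the Chow form of $Y_j$, which is $O(h_j)$. Hence all the limits above are finite, and $\hb_A\le d\hb_O+C$ on a dense open set. We say that a statement holds for \emph{generic} $y$ if the points of $Y(\F_0)$ where it fails are not Zariski dense.

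\begin{lemma}\label{lem:hilbert}
Let $W\subset\PP^1\times\PP^N$ be an integral closed subvariety of dimension $d+1$ that dominates $\PP^1$, with fibers of degree at most $R$. Put $e=\cO(0,1)^{d+1}\cdot W$. There are $m_0$ and $C$, depending only on $N$ and $R$, such that
\[
\Bigl|h^0(W,\cO(0,m))-\frac{e\,m^{d+1}}{(d+1)!}\Bigr|\le C(e+1)m^d\qquad(m\ge m_0).
\]
\end{lemma}

\begin{proof}
The projection $\pi:W\to\PP^1$ is flat. Its generic fiber is geometrically reduced and equidimensional of bounded degree, so the Hilbert polynomial of the fibers lies in a finite set. By \cite[Lecture 14]{Mum}, the ideal sheaves of all the fibers are $m_0$-regular for some $m_0=m_0(N,R)\ge1$. For $m\ge m_0$ the sheaf $\pi_*\cO(0,m)$ is therefore a quotient of a trivial bundle, and the higher direct images vanish. Hence $h^0(W,\cO(0,m))$ equals the Euler characteristic $\chi(m)$. This is a polynomial of degree at most $d+1$, in which $m^{d+1}$ has coefficient $e/(d+1)!$.

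The degree of a nondegenerate projective variety exceeds its codimension. Applied to the very ample bundle $\cO(1,m)$, this gives
\[
0\le\chi(m)\le h^0(W,\cO(1,m))\le em^{d+1}+(d+1)Rm^d+d+1 .
\]
Interpolating at $m_0,\dots,m_0+d+1$ shows that every coefficient of $\chi$ is $O(e+1)$.
\end{proof}

The next statement is Siu's inequality \cite[Thm 2.2.15]{Laz}, with an exceptional divisor whose degree does not depend on $j$.

\begin{proposition}\label{prop:siu}
Let $A,A'$ be $\Q$-systems on $Y$ with $[A^{n+1}]>(n+1)[A^nA']$. Then $\hb_A(y)\ge\hb_{A'}(y)$ for generic $y$.
\end{proposition}

\begin{proof}
Multiply $A$ and $A'$ by the same large divisible integer, and add $O+(1:t)$ to both. The hypothesis persists and the conclusion is unchanged. So we may assume that $A_j$ and $A'_j$ define birational morphisms of $\cY_j$. By Bertini's theorem, general members $Z_1,\dots,Z_m$ of $|A'_j|$ are integral and distinct. They dominate $\PP^1$, and the map $\psi_j$ defined by $A_j$ is birational on each of them.

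Apply Lemma \ref{lem:hilbert} to the images of $\cY_j$ and of the $Z_i$ in $\PP^1\times\PP^N$. The sections of $\cO(0,m)$ on the first image that vanish on all the others form a space of dimension at least
\[
\frac{m^{n+1}}{(n+1)!}\bigl(A_j^{n+1}-(n+1)A_j^nA'_j\bigr)-Cm^nh_j ,
\]
with $C$ independent of $j$ and $m$. For one large $m$ this is positive for almost all $j$. Choose a nonzero section $s_j$ in this space. On $\cY_j$ the divisor $\operatorname{div}(s_j)-\sum Z_i$ is effective and has class $m(A_j-A_j')$. Hence $h_{A_j}(y_j)\ge h_{A'_j}(y_j)$ whenever $s_j(y_j)\ne0$.

On $Y_j$ the section $s_j$ is a form of degree $m$ in the coordinates of $\psi_j$. These forms define a form over the ultrapower of $K_0$ that does not vanish identically on $Y$. Its zeros in $Y(\F_0)$ are not Zariski dense.
\end{proof}

Taking for $A'$ a multiple of $F$, we obtain the analogue of Zhang's inequality \cite{Zha}.

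\begin{corollary}\label{cor:zhang}
If $(A^n)>0$ and $\varepsilon>0$, then for generic $y$
\[
\hb_A(y)\ge\frac{[A^{n+1}]}{(n+1)(A^n)}-\varepsilon .
\]
\end{corollary}

\section{Small points and their jets}\label{sec:small}

In this section and the next, $V/\F_0$ is a geometrically integral affine variety of dimension $n\ge1$.

\begin{definition}\label{def:small}
A set $\Pi\subset V(\F_0)$ is \emph{small} if $\hb_O$ is bounded on $\Pi$ and there are $\Q$-systems $L_m$, regular at the points of $\Pi$, such that
\[
\inf_m\,(L_m^n)>0,\qquad \sup_m\,\bigl((L_m+O)^n\bigr)<\infty,\qquad \lim_{m\to\infty}\ \sup_{y\in\Pi}\hb_{L_m}(y)=0 .
\]
\end{definition}

For a fixed system $A$, the numbers $(L_m^iA^{n-i})$ are then bounded independently of $m$. Put
\[
\mu_m(A)=[L_m^nA]/(L_m^n).
\]

\begin{lemma}\label{lem:equi}
Let $\Pi$ be small and Zariski dense, let $A$ be a system, and let $\varepsilon>0$. The sequence $\mu_m(A)$ is bounded. For every large $m$ we have $\hb_A(y)\le\mu_m(A)+\varepsilon$ for generic $y\in\Pi$.
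\end{lemma}

\begin{proof}
The heights $\hb_{L_m+A}$ are generically bounded on $\Pi$, uniformly for large $m$. So Corollary \ref{cor:zhang} bounds $[(L_m+A)^{n+1}]$, and with it $\mu_m(A)$.

Choose a rational $c_m$ with $\varepsilon/3<c_m-\mu_m(A)<2\varepsilon/3$, and put $G=qL_m+c_mF$. Then
\[
\frac{[G^{n+1}]}{n+1}-[G^nA]\ \ge\ \frac\varepsilon3\,q^n(L_m^n)-nc_mq^{n-1}(L_m^{n-1}A).
\]
Fix an integer $q$ so large that the right side is positive for all $m$. Proposition \ref{prop:siu} gives $\hb_A(y)\le q\hb_{L_m}(y)+c_m$ for generic $y$. For large $m$ the first term is at most $\varepsilon/3$ on $\Pi$.
\end{proof}

\subsection{Jets}
Let $S$ be a smooth variety over a field of characteristic zero with a derivation $\partial$. The derivations of $\cO_S$ that extend $\partial$ are the local sections of a torsor $JS\to S$ under the tangent bundle. Its class in $H^1(S,T_S)$ is the Kodaira--Spencer class. The construction is functorial, and it commutes with products, \'etale pullback and algebraic field extensions. A rational point $y$ has a natural lift $\nabla y\in JS$, given in affine coordinates by $(y,\partial y)$; see \cite{Bui}. We write $JV$ for the jet space of a smooth dense affine open subset of $V$. It is birational to $V\times\A^n$ over $V$.

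Consider the derivations of $\F_0(V)$ whose restriction to $\F_0$ is a multiple of $\partial$. Let $\Omega$ be the dual of this $\F_0(V)$-vector space. It has dimension $n+1$ and is spanned by the differentials $d\varphi$ of rational functions. The terms of $\theta\in\Omega$ are rational $1$-forms $\theta_j$ on the complex varieties $\cV_j$. We may also view $\theta$ as a rational function on $JV$, and then $y_j^*\theta_j=\theta(\nabla y)_j\,dt$.

A \emph{frame} is a finite list $\theta_1,\dots,\theta_s$ that spans $\Omega$. It defines two systems. The system $D$ on $V$ is given by the wedge products of $n+1$ of the $\theta_a$. The system $T$ on $JV$ is $(\theta_1:\cdots:\theta_s)$.

\begin{proposition}\label{prop:upper}
Suppose that $\Pi$ is small and that $\nabla\Pi$ is Zariski dense in $JV$. For every frame and every $\varepsilon>0$, the inequality
\[
\hb_D(y)-(n+1)\hb_T(\nabla y)\le\varepsilon
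\]
holds for a Zariski dense set of $y\in\Pi$.
\end{proposition}

\begin{proof}
On a model $\cV_j$ where $D_j$ is a morphism, the forms $\theta_{a,j}$ generate a vector bundle $\mathcal E$ of rank $n+1$ with determinant $D_j$. The bundle $\PP(\mathcal E)$ of its one-dimensional quotients is a model of $JV_j$, and $T_j=\cO_{\PP(\mathcal E)}(1)$. Thus $T_j^n$ pushes forward to $1$, and $T_j^{n+1}$ pushes forward to $D_j$.

Put $G=qL_m+T$ on $JV$. All terms in the expansion of $[G^{2n+1}]$ are nonnegative, so
\[
[G^{2n+1}]\ge\binom{2n+1}{n}q^n[L_m^nD],\qquad (G^{2n})=\binom{2n}{n}q^n(L_m^n)+O(q^{n-1}).
\]
The error is uniform in $m$. Indeed, on the generic fiber $T$ is dominated by a multiple of the sum of $O$ and the hyperplane class of the factor $\A^n$, and the numbers $(L_m^iO^{n-i})$ are bounded.

Let $\delta>0$, and note that $(n+1)\binom{2n+1}{n}=(2n+1)\binom{2n}{n}$. Since $\mu_m(D)$ is bounded, Corollary \ref{cor:zhang} provides an integer $q$ such that, for every $m$,
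\[
q\hb_{L_m}+\hb_T\ge\frac{\mu_m(D)}{n+1}-\delta
\]
generically on $JV$. Now choose $m$ so large that $q\hb_{L_m}\le\delta$ on $\Pi$, and that Lemma \ref{lem:equi} gives $\hb_D\le\mu_m(D)+\delta$ generically on $\Pi$. For every $y\in\Pi$ whose jet avoids a certain proper closed subset of $JV$, we obtain
\[
\hb_D(y)-(n+1)\hb_T(\nabla y)\le(2n+3)\delta .\qedhere
\]
\end{proof}

\section{Height gap for frames}\label{sec:gap}

\begin{definition}\label{def:bounded}
Let $\eta\ne0$ be a regular $\nu$-canonical form on a smooth projective model of $V$. We call $\eta$ \emph{bounded} if $V$ and $\eta$ descend to the function field $\C(M)\subset\F_0$ of a complex variety $M$ in such a way that, after spreading out, the integrals
\[
\int_{V_\tau(\C)}|\eta_\tau|^{2/\nu}
\]
are bounded for $\tau$ in a dense Zariski open subset of $M(\C)$.
\end{definition}

This property persists when $\C(M)$ is replaced by a larger finitely generated subfield of $\F_0$.

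\begin{proposition}\label{prop:lower}
Let $\eta$ and $r\eta$ be bounded $\nu$-canonical forms, with $r\in\F_0$. For every $\varepsilon>0$ there is a frame such that, for generic $y\in V(\F_0)$,
\[
\hb_D(y)-(n+1)\hb_T(\nabla y)\ge\frac{\hb(r)}\nu-\varepsilon .
\]
\end{proposition}

Choose one field $\C(M)$ that works for both forms. By the toroidalization theorem of Abramovich and Karu \cite[Thm 2.1]{AK}, the family has a birational model $\pi:\fX\to M$ in which $\fX$ and $M$ are smooth and projective, and $\pi$ is toroidal for simple normal crossing divisors $E'\subset\fX$ and $E_M\subset M$. In particular $\pi^*\Omega^1_M(\log E_M)\to\Omega^1_\fX(\log E')$ is a locally split injection. Put $E=\pi^{-1}(E_M)_{\mathrm{red}}\subset E'$. The injection factors through $\Omega^1_\fX(\log E)$, so
\[
\Omega^{\log}=\Omega^1_\fX(\log E)/\pi^*\Omega^1_M(\log E_M)
\]
is locally free of rank $n$. In particular $\pi$ is smooth over $M\setminus E_M$.

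\begin{lemma}\label{lem:log}
The forms $\eta$ and $r\eta$ are regular sections of $(\det\Omega^{\log})^{\otimes\nu}$.
\end{lemma}

\begin{proof}
It suffices to check regularity of $\eta$ along each prime divisor $P$ of $\fX$. If $P$ dominates $M$, this is the birational invariance of regular pluricanonical forms. If $P$ does not dominate $M$ and is not in $E$, it is the closure of the preimage of a divisor of $M\setminus E_M$. A pole along $P$ would make the fiber integrals unbounded near that divisor.

Suppose that $P\subset E$. Near the image of a general point of $P$, take coordinates $u_1,\dots,u_b$ on $M$ in which $E_M$ is defined by $u=u_1\cdots u_c$. Put $\Theta=\eta\wedge(du_1\cdots du_b/u)^{\otimes\nu}$. By Fubini's theorem, $|\Theta|^{2/\nu}|u|^{2\delta}$ is integrable over the preimage of a small polydisc for every $\delta>0$. Hence
\[
\nu^{-1}\ord_P\Theta+\delta\ord_P(u\circ\pi)>-1 .
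\]
Letting $\delta\to0$ gives $\ord_P\Theta\ge-\nu$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
The inclusion $\C(M)\subset\F_0$ gives morphisms $\tau_j:\PP^1\to M$ whose images are not in $E_M$, with $\deg\tau_j^*E_M\le Ch_j$. Let $S_j$ be the support of $\tau_j^*E_M$. Fix an integer $R>nC/\varepsilon$. Call $v\in S_j$ \emph{deep} if $\ord_v\tau_j^*E_M>R$. There are at most $Ch_j/R$ deep places. Choose $\rho_j\in K_0^\times$ whose divisor of zeros is the reduced divisor $S_j$. These functions define an element $\rho\in\F_0$.

Embed $\fX$ in a projective space so that $\Omega^1_\fX(\log E)(1)$ is globally generated. Dividing by one homogeneous coordinate, we obtain rational functions $g_b$ from the coordinates and rational forms $\alpha_a$ from generators of this sheaf. Where the $b$-th coordinate does not vanish, the $\alpha_a/g_b$ generate $\Omega^1_\fX(\log E)$. Next cover $\fX$ by finitely many open sets with \'etale coordinates $z_i$ in which $E$ is defined by $z_1\cdots z_c$, where $c$ depends on the chart. Let $\Phi\subset\F_0(V)$ consist of $t$ and all the functions
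\[
z_i\rho^{-\ell},\qquad 0\le\ell\le R .
\]
Our frame consists of the forms
\[
\rho\,\alpha_a\prod_{\varphi\in\Phi}\varphi^{2e_\varphi}
\qquad\text{and}\qquad
g_b\,\rho^{e}\Bigl(\prod_{\varphi'\ne\varphi}\varphi'^{\,2e_{\varphi'}}\Bigr)d\varphi\quad(\varphi\in\Phi),
\]
where all the exponents $e,e_\varphi$ range over $\{0,1\}$.

Let $y$ be generic. Fix $j$ in a suitable member of $\cU$ and omit it from the notation. The point $y$ gives a morphism $\widetilde y:\PP^1\to\fX$ over $\tau$. Its image lies neither in $E$ nor in the zero locus of $\eta$. By Lemma \ref{lem:log}, the line bundle $\widetilde y^*(\det\Omega^{\log})^{\otimes\nu}$ has two nonzero sections with ratio $r$. Therefore
\begin{equation}\label{eq:logdegree}
\deg\widetilde y^*\Omega^{\log}\ge h(r)/\nu .
\end{equation}

Let $W$ be the fiber of $\Omega^1_{V/\C}$ at $y$, a $K_0$-vector space of dimension $n+1$. For $v\in\PP^1$, let $g_v$, $\rho_v$ and $\varphi_v$ be elements of least order at $v$ in the sets $\{g_b(y)\}$, $\{1,\rho\}$ and $\{1,\varphi(y)\}$. Let $Q_v\subset W$ be the $\cO_v$-module generated by
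\begin{equation}\label{eq:generators}
\frac{\rho}{\rho_v}\cdot\frac{\alpha_a}{g_v}\qquad\text{and}\qquad\frac{d\varphi}{\varphi_v^2}.
\end{equation}
The frame generates the module $g_v\rho_v\prod\varphi_v^2\cdot Q_v$. So the $Q_v$ are the stalks of a vector bundle $Q$ on $\PP^1$, which differs from the sheaf generated by the frame by a twist with a line bundle. Let $Q^y$ be the image of $Q$ under $y^*:W\to K_0\,dt$. The twist cancels in the difference
\begin{equation}\label{eq:difference}
h_D(y)-(n+1)h_T(\nabla y)=\deg Q-(n+1)\deg Q^y .
\end{equation}

The form $\widetilde y^*(\alpha_a/g_v)$ has at most a simple pole at $v$, and it has none if $v\notin S$. The function $\rho/\rho_v$ has a simple zero at $v\in S$ and is a unit otherwise. Finally, $d\varphi(y)/\varphi_v^2$ is regular at $v$. Thus $Q^y\subset\Omega^1_{\PP^1}$, and $\deg Q^y\le-2$.

Let $Q'$ be the image of $Q$ in $W/K_0\,dt$, which is the generic fiber of $\widetilde y^*\Omega^{\log}$. Since $t\in\Phi$, the kernel of $Q\to Q'$ contains $\Omega^1_{\PP^1}$. Hence $\deg Q\ge\deg Q'-2$. We compare $Q'$ with $\widetilde y^*\Omega^{\log}$ at each place.

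If $v\notin S$, the first generators in \eqref{eq:generators} show that $Q'_v\supset(\widetilde y^*\Omega^{\log})_v$. If $v$ is deep, they show that $Q'_v$ contains a submodule of colength $n$ in $(\widetilde y^*\Omega^{\log})_v$. Suppose that $v\in S$ is not deep, and take a chart containing $\widetilde y(v)$. For $i\le c$ we have
\[
\ell:=\ord_vz_i(y)\le\ord_v\tau^*E_M\le R .
\]
So $\varphi=z_i\rho^{-\ell}$ belongs to $\Phi$, and $\varphi(y)$ is a unit at $v$. Modulo $dt$ we have $d\varphi=\varphi\,dz_i/z_i$, whence $dz_i/z_i\in Q'_v$. For $i>c$ we have $dz_i\in Q_v'$, since $z_i(y)$ is regular at $v$. Again $Q'_v\supset(\widetilde y^*\Omega^{\log})_v$.

It follows that $\deg Q'\ge\deg\widetilde y^*\Omega^{\log}-nCh_j/R$. Together with \eqref{eq:logdegree} and \eqref{eq:difference}, this gives
\[
h_D(y)-(n+1)h_T(\nabla y)\ge\frac{h(r)}\nu-\varepsilon h_j+2n .
\]
Divide by $h_j$ and take the limit.
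\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jets}]
Take the frame of Proposition \ref{prop:lower} for $\varepsilon=\hb(r)/3\nu$. If $\nabla\Pi$ were Zariski dense, Proposition \ref{prop:upper} would give a point at which $2\varepsilon\le\hb_D-(n+1)\hb_T\le\varepsilon$.
\end{proof}

\section{More on K3 surfaces}\label{sec:K3}

Let $f$ be a loxodromic automorphism of a K3 surface $X$ over an algebraically closed field of characteristic zero, and let $H$ be ample. The following facts are standard \cite{Can,Kaw}. The classes $L^\pm$ are nonzero, nef and isotropic. They span a hyperbolic plane with negative definite orthogonal complement. Writing $H=L^++L^-+H'$, we have
\begin{equation}\label{eq:growth}
(f^m)^*H=\lambda^mL^++\lambda^{-m}L^-+O(1)\qquad(m\in\Z).
\end{equation}
The class $L=L^++L^-$ is nef and big. Since $H'\cdot f^*H'\ge H'^2$ and $2L^+\cdot L^-\ge H^2\ge2$, we also have
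\begin{equation}\label{eq:lambda}
H\cdot f^*H\ge H^2+(\lambda+\lambda^{-1}-2)\,L^+\cdot L^-\ge\lambda .
\end{equation}

\begin{lemma}\label{lem:curves}
For an irreducible curve $C\subset X$, the following are equivalent: $C$ is periodic; the degrees $H\cdot f^m(C)$ are bounded for $m\in\Z$; $L\cdot C=0$. There are finitely many such curves. They are contracted by a morphism $X\to\overline X$ to a projective surface with du Val singularities. The class $L$ is ample on $\overline X$. On $X$ it is the sum of an ample class and an effective $\R$-divisor supported on $Z_f$.
\end{lemma}

\begin{proof}
The first condition implies the second, which implies the third by \eqref{eq:growth}. By the Hodge index theorem, the curves orthogonal to $L$ are $(-2)$-curves and span a negative definite lattice. So they are finite in number, $f$ permutes them, and they form a contractible du Val configuration. The last two assertions follow from the Nakai criterion for real classes. For the last one, subtract from $L$ a small multiple of an effective divisor supported on $Z_f$ that is negative on each component of $Z_f$.
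\end{proof}

Over $\Kb$, it follows that $\hh=h_L+O(1)$ is bounded below off $Z_f$. Applying this to $f^mx$ as $m\to\pm\infty$ gives $\hh^\pm(x)\ge0$. Consequently
\begin{equation}\label{eq:orbit}
0\le\hh(f^{\pm1}x)\le\lambda\hh(x)\qquad(x\notin Z_f).
\end{equation}

\subsection{Moduli}
We use the following facts from \cite{BB} and \cite[Chap 2, 5, 6]{Huy}. Suppose that $H$ is primitive with $H^2=2d$. Then $3H$ is very ample. By the Torelli theorem, $(X,H)$ is determined by its period point in an arithmetic quotient $\mathcal F_d$, and period maps to $\mathcal F_d$ are algebraic. The Hodge bundle is ample on the Baily--Borel compactification of $\mathcal F_d$. A modular form $s$ of weight $w$ assigns to $(X,H)$ a $w$-canonical form $s(X)$, algebraically in families. If $s$ is a cusp form, its Petersson norm is bounded:
\begin{equation}\label{eq:cusp}
\sup_{(X,H)/\C}\ \int_{X(\C)}|s(X)|^{2/w}<\infty .
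\end{equation}
Fix $w$ for which the cusp forms of weight $w$ embed $\mathcal F_d$ in a projective space, and let $p(X)$ be the image of the period point. By Lemma \ref{lem:quasifinite}, for surfaces over $\Kb$ we have
\begin{equation}\label{eq:period}
C^{-1}h(X)\le h(p(X))\le Ch(X).
\end{equation}

Let $\mathcal T$ be the locally closed subset of a Hilbert scheme that parametrizes the graphs of automorphisms $f$ with $H\cdot f^*H\le\Delta$ of such surfaces $X\subset\PP^N$, embedded by $|3H|$. It is of finite type over $\C$. Since $2d\le\Delta$, only finitely many $d$ occur.

\begin{lemma}\label{lem:normal}
There is $C=C(\Delta)$ such that the following holds for every such triple $(X,H,f)$ over a finite extension $K/K_0$. Over an extension of $K$ of degree at most $C$, there is a basis of $H^0(X,3H)$ for which the point of $\mathcal T$ has height at most $Ch(X)$. In particular $h(X)>0$ if $X$ is nonisotrivial.
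\end{lemma}

\begin{proof}
A K3 surface has no nonzero vector fields. Hence it has finitely many automorphisms of bounded degree, and $\mathrm{PGL}_{N+1}$ acts on $\mathcal T$ with finite stabilizers. By the Torelli theorem, each fiber of $\mathcal T\to\mathcal F_d$ is a finite union of orbits. Rosenlicht's theorem on generic quotients and Noetherian induction give a constructible set $\mathcal T'\subset\mathcal T$ that meets every orbit in a nonempty finite set. The projective coordinate systems that bring $(X,f)$ into $\mathcal T'$ form a nonempty finite set of bounded size, which is Galois stable. So one of them is defined over an extension of bounded degree. Now apply Lemma \ref{lem:quasifinite} to the strata of $\mathcal T'$, which are quasi-finite over $\mathcal F_d$. If $h(X)=0$, the resulting point of $\mathcal T$ is constant.
\end{proof}

\subsection{Limits}
A \emph{limit triple} is a point $(X,H,f)$ of $\mathcal T(\F)$ such that, for almost all $j$, the surface $X_j$ is nonisotrivial and $f_j$ is loxodromic.

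Spreading out a basis of $\NS(X)$ gives isometric embeddings $\NS(X)\to\NS(X_j)$ that commute with the automorphisms and send $H$ to $H_j$. By \eqref{eq:growth}, $f$ is then loxodromic, and the embeddings send $L^\pm$ to $L_j^\pm$. The terms of a periodic curve are periodic, so $(Z_f)_j\subset Z_{f_j}$ for almost all $j$.

\begin{lemma}\label{lem:height}
For a limit triple there is a constant $C_1$ such that, for almost all $j$,
\[
h(x)\le C_1\bigl(\hh(x)+h_j\bigr)\qquad\text{for all }x\in X_j(\Kb)\setminus Z_{f_j}.
\]
\end{lemma}

\begin{proof}
Choose projective embeddings of $X$ over $\F$ whose classes form a basis of $\NS(X)_\R$. Their terms define heights $h_G$ on $X_j(\Kb)$, linear in $G\in\NS(X)_\R$. Each instance of additivity, functoriality or positivity of Weil heights follows from finitely many polynomial identities. Here these identities have coefficients in $\F$, so the errors are $O(h_j)$, uniformly in $x$. Thus $h_{L^\pm}\circ f_j^{\pm1}=\lambda h_{L^\pm}+O(h_j)$, and Tate's telescoping sum gives $\hh=h_L+O(h_j)$. By Lemma \ref{lem:curves}, there is $\delta>0$ with $h_L\ge\delta h-O(h_j)$ off $(Z_f)_j$.
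\end{proof}

\section{Invariant differential equations}\label{sec:invariant}

Put $U=X\setminus Z_f$, which is the smooth locus of $\overline X$. Let $\cN\subset\Sym^d\Omega^1_X$ be an invertible subsheaf, with $d\ge1$. Contraction gives a homomorphism
\[
T_X\longrightarrow\Sym^{d-1}\Omega^1_X\otimes\cN^{-1}.
\]
We write $J_\cN X$ for the pushout of the torsor $JX$ along this homomorphism.

\begin{lemma}\label{lem:kummer}
Let $f$ be a loxodromic automorphism of a complex projective K3 surface, and suppose that $L\cdot\cN=0$. There are an abelian surface $A$ and a finite Galois cover $A\to\overline X$, \'etale over $U$, to which $f$ lifts. The pullback of $\cN|_U$ is generated by a translation invariant symmetric form.
\end{lemma}

\begin{proof}
The orbifold $\overline X$ has a Ricci-flat K\"ahler metric in the class $L$ \cite{KT}. The sheaf $\cN|_U$ extends to an orbifold line bundle of degree $L\cdot\cN=0$, which therefore has a metric of zero mean curvature. By Hartogs' theorem, the inclusion of $\cN$ extends to a section of the orbifold bundle $\Sym^d\Omega^1\otimes\cN^{-1}$. This bundle has zero mean curvature, so the section is parallel by the Bochner formula.

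The tangent lines on which the section vanishes form a nonempty finite set preserved by holonomy. Hence the restricted holonomy group fixes a complex line, and the metric is locally a product of metrics on two curves. Being Ricci-flat, it is flat. A compact flat orbifold is developable \cite[Chap III.$\mathcal G$]{BH}, so $\overline X=\C^2/\Gamma$ for a crystallographic group $\Gamma$. Let $\Lambda\subset\Gamma$ be the lattice of translations. The torus $A=\C^2/\Lambda$ is finite over $\overline X$, hence projective.

The universal cover of $U$ is the complement of a discrete set in $\C^2$. Thus $f$ lifts to an automorphism of $\C^2$ that normalizes $\Gamma$ and its characteristic subgroup $\Lambda$. Finally, a parallel line subbundle of $\Sym^d\Omega^1_A$ is generated by a constant form.
\end{proof}

\begin{proposition}\label{prop:nosection}
Let $X/\Kb$ be a nonisotrivial K3 surface with a loxodromic automorphism $f$.
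\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The torsor $JX$ has no section over $U$.
\item If $L\cdot\cN=0$, the torsor $J_\cN X$ has no section over $U$.
\end{enumerate}
Both assertions also hold for every limit triple over $\F$.
\end{proposition}

\begin{proof}
A section as in (i) is a derivation $\delta$ of $\cO_U$ extending $\partial$. By normality it extends to $\overline X$. Let $(R,\mathfrak m)$ be the completed local ring at a singular point. If $\delta z$ were a unit for some $z\in\mathfrak m$, Zariski's lemma \cite[Thm 30.1]{Mat} would give $R\simeq R'[[z]]$. Then $R'$ would be normal of dimension one, and $R$ would be regular. So $\delta\mathfrak m\subset\mathfrak m$, and $\delta$ lifts to the blowup of the point. This blowup again has du Val singularities. After finitely many steps, $\delta$ lifts to $X$. Hence the Kodaira--Spencer class of $X$ vanishes and its period map is constant. This contradicts Lemma \ref{lem:normal}.

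For (ii), the field $\Kb$ is abstractly isomorphic to $\C$, so Lemma \ref{lem:kummer} gives a cover $A\to\overline X$ over $\Kb$. Let
\[
\kappa:H^0(A,\Omega^1_A)\longrightarrow H^1(A,\cO_A)
\]
be the Kodaira--Spencer map. It sends a form $\xi$ to the class of the pushout of $JA$ along $\xi$. If $\kappa$ were zero, $JA$ would have a section, and its average over the Galois group would contradict (i). So $\kappa\ne0$. We claim that $\kappa$ is injective.

Spread $A$ out over a complex curve. The linear part of the lift of $f$ acts on the variation of Hodge structure $H^1$. On $H^{1,0}$ it has eigenvalues $\alpha,\beta$ with $|\alpha|>1>|\beta|$, and on $H^{0,1}$ it has eigenvalues $\overline\alpha,\overline\beta$. It commutes with $\kappa$, so $\alpha$ or $\beta$ is real. That number is an irrational unit and a double root of the characteristic polynomial on $H^1$. Hence $\alpha$ and $\beta$ are conjugate real quadratic units.

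Now $H^1_\R$ is the sum of two eigenspaces of rank two, and $\kappa$ respects this decomposition. If $\kappa$ vanishes on one summand, the Hodge decomposition of that summand is flat, so its monodromy is abelian. By Galois conjugation, the whole monodromy group is abelian. It is then finite by Deligne's semisimplicity theorem, and the variation is locally constant \cite[4.1.2, 4.2.9]{Del}. This contradicts $\kappa\ne0$ and proves the claim.

Suppose that $J_\cN X$ has a section over $U$. Pull it back to $A$ and extend it over the finitely many missing points. On $A$ the contraction is a nonzero constant linear map. Composing it with a suitable linear form, we obtain $\xi\ne0$ with $\kappa(\xi)=0$. This contradiction proves (ii).

For a limit triple, a section over $U$ would have terms over $X_j\setminus Z_{f_j}$, and $L_j\cdot\cN_j=L\cdot\cN$ for almost all $j$. So the last assertion follows from the first two.
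\end{proof}

\begin{theorem}\label{thm:rigid}
Let $(X_i,H_i,f_i)$, $1\le i\le e$, be limit triples. For $I\subset\{1,\dots,e\}$ put $X_I=\prod_{i\in I}X_i$. Let $W\subset\prod_iJX_i$ be an irreducible closed subvariety that is periodic under $\prod_iJf_i$, and let $V$ be the closure of its image in $\prod_iX_i$. Assume that $V$ dominates every $X_i$. Then there is a set $I$ for which $V\to X_I$ is dominant and generically finite, and $W\to JX_I$ is dominant. In particular $\dim W\ge2\dim V$.
\end{theorem}

\begin{proof}
After passing to an iterate, $W$ is invariant. We will use the following observation twice. Let $g$ be an automorphism of an irreducible variety $P$, and let $W'$ be an invariant closed subvariety of $P\times X_i$ or of $P\times JX_i$. Choose a countable algebraically closed field $k_1\subset\F$ over which all these data and $H_i$ are defined, and a point $a\in P(\F)$ generic over $k_1$. The points $g^ma$ are all generic, hence conjugate under $\operatorname{Aut}(\F/k_1)$. The fiber of $W'$ over $g^ma$ is the image of the fiber $W'_a$ under $f_i^m$. Therefore, if a divisor or a line bundle $G$ on $X_i$ is canonically attached to $W'_a$, then
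\begin{equation}\label{eq:constant}
H_i\cdot(f_i^m)_*G\quad\text{is independent of }m\in\Z .
\end{equation}

Choose $I$ maximal such that $V\to X_I$ is dominant. Let $i\notin I$, and let $W'$ be the closure of the image of $V$ in $X_I\times X_i$. Its generic fiber over $P=X_I$ has dimension at most one. If it is a curve, it lies in $Z_{f_i}$ by \eqref{eq:constant} and Lemma \ref{lem:curves}. This is impossible because $V$ dominates $X_i$. Hence $V\to X_I$ is generically finite.

Next choose $I'\subset I$ maximal such that $W\to JX_{I'}\times X_{I\setminus I'}$ is dominant. Suppose that there is $i\in I\setminus I'$. Put $P=JX_{I'}\times X_{I\setminus(I'\cup\{i\})}$, and let $W'$ be the closure of the image of $W$ in $P\times JX_i$. It is a proper subvariety that dominates $P\times X_i$. Over the generic point of $X_i$, the fiber $W'_a$ is therefore a nonempty finite set or a curve in an affine plane.

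If it is finite, its barycenter is a rational section of $JX_i$. By \eqref{eq:constant} and Lemma \ref{lem:curves}, the polar curves of this section lie in $Z_{f_i}$. So it is regular off $Z_{f_i}$, contrary to Proposition \ref{prop:nosection}(i).

If it is a curve, let $\Psi$ be its reduced equation, of degree $d\ge1$. For a point $z$ of the plane and a tangent vector $u$, write
\[
\Psi(z+u)=p(u)+q_z(u)+\text{terms of degree at most }d-2\text{ in }u,
\]
where $p$ and $q_z$ are homogeneous of degrees $d$ and $d-1$. The form $p$ does not depend on $z$. It spans a saturated invertible subsheaf $\cN\subset\Sym^d\Omega^1_{X_i}$. By \eqref{eq:constant} and \eqref{eq:growth}, we have $L^+\cdot\cN=L^-\cdot\cN=0$. The difference $q_{z+u}-q_z$ is the contraction of $p$ with $u$. So $z\mapsto q_z\otimes p^{-1}$ is a rational trivialization of $J_\cN X_i$, and it does not change when $\Psi$ is rescaled. As before, its polar curves lie in $Z_{f_i}$. This contradicts Proposition \ref{prop:nosection}(ii). Hence $I'=I$.
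\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Any finite collection of data descends to a finitely generated subfield of $k$, which embeds in $\C$. So we may assume that $k=\C$ and $[K:K_0]\le\gamma$. By Tsen's theorem, the primitive class proportional to $H$ is a line bundle over $K$. Replacing $H$ by it does not increase $\hh$ or $H\cdot f^*H$. Thus we may assume that $H$ is primitive.

\begin{proposition}\label{prop:count}
There are $N$ and $c>0$, depending only on $\Delta$ and $\gamma$, such that at most $N$ points $x\in X(K)\setminus Z_f$ satisfy $\hh(x)\le ch(X)$.
\end{proposition}

\begin{proof}
Suppose not. Then there are triples $(X_j,H_j,f_j)$ over fields $K_j$, with $H_j^2$ constant, and sets $\Sigma_j\subset X_j(K_j)\setminus Z_{f_j}$ of $j$ points, each satisfying $\hh\le h(X_j)/j$. The Hodge heights are positive rational numbers with bounded denominators. So they are comparable to the integers $h_j=\lceil h(X_j)\rceil$, which we use to define $\F_0$ and $\F$.

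\emph{The limit.} Enlarge $K_j$ by a bounded degree and choose coordinates as in Lemma \ref{lem:normal}. We obtain a limit triple $(X,H,f)$. By Lemma \ref{lem:height}, the points of $\Sigma_j$ have height $O(h_j)$. Now replace $K_j$ by the field generated over $K_0$ by these points and by the point of $\mathcal T$. Its degree $e$ is the same for almost all $j$. It is generated by at most $e$ elements of height $O(h_j)$, and a general $\C$-linear combination of them is a primitive element $\alpha_j$ of height $O(h_j)$.

Put $\K=\F_0(\alpha)$, an extension of degree $e$. By trace duality, the coordinates of $a\in K_j$ in the basis $1,\alpha_j,\dots,\alpha_j^{e-1}$ have height $O(h(a)+h_j)$. Hence every sequence in the fields $K_j$ of height $O(h_j)$ defines an element of $\K$. In particular $X$ and $f$ are defined over $\K$.

Let $\Sigma\subset X(\K)$ be the set of points whose terms satisfy $x_j\notin Z_{f_j}$ and $\lim\hh(x_j)/h_j=0$. It is infinite and disjoint from $Z_f$. By \eqref{eq:orbit} and Lemma \ref{lem:height},
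\begin{equation}\label{eq:sigma}
f(\Sigma)=\Sigma,\qquad\lim h(x_j)/h_j\le C_1\quad(x\in\Sigma).
\end{equation}
A one-dimensional component of the Zariski closure of $\Sigma$ would be a periodic curve. Therefore $\Sigma$ is dense in $X$.

\emph{A variety with dense jets.} Let $\sigma$ range over the $\F_0$-embeddings $\K\to\F$. Each conjugate $(X^\sigma,H^\sigma,f^\sigma)$ is a limit triple, because its terms are conjugates of the $(X_j,H_j,f_j)$. For $x\in\Sigma$ put $\underline x=(\sigma x)_\sigma\in\prod_\sigma X^\sigma$. The Zariski closure of the jets $\nabla\underline x$ is invariant under $\prod Jf^\sigma$, so its components are periodic. Choose a component $W$ that dominates $X$.

Let $\Sigma'$ be the set of $x\in\Sigma$ that lie in the standard affine chart of $\PP^N$ and satisfy $\nabla\underline x\in W$. The jets of these points are dense in $W$. So $\Sigma'$ is dense in $X$, and $\sigma\Sigma'$ is dense in $X^\sigma$. The closure $\overline V$ of $\{\underline x:x\in\Sigma'\}$ is thus irreducible and dominates every $X^\sigma$. Put $n=\dim\overline V$. Let $\mathcal I$ be the collection of sets $I$ of embeddings for which $\overline V\to\prod_{\sigma\in I}X^\sigma$ is dominant and generically finite. By Theorem \ref{thm:rigid}, the collection $\mathcal I$ is nonempty and $\dim W\ge2n$.

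Expand the affine coordinates of each $x\in\Sigma'$ in the basis $1,\alpha,\dots,\alpha^{e-1}$. This gives a set $\Pi\subset\A^{Ne}(\F_0)$. Let $V$ be its Zariski closure. Over $\F$, a linear change of coordinates takes these points to the points $\underline x$ and identifies $V$ with a dense open subset of $\overline V$. Hence $V$ is geometrically integral. Since $\dim JV=2n\le\dim W$, the set $\nabla\Pi$ is Zariski dense in $JV$. We now verify the hypotheses of Theorem \ref{thm:jets}, which will be a contradiction.

\emph{The set $\Pi$ is small.} The height $\hb_O$ is bounded on $\Pi$ by \eqref{eq:sigma}. For $m\in\Z$, the coefficients of the polynomial
\[
\prod_\sigma\Bigl(\sum_{i=0}^N\sigma(f^mx)_i\,U_i\Bigr)
\]
in the variables $U_i$ define a system $A_m$ on $V$ over $\F_0$. It is a morphism on $\overline V$, with class $3\sum_\sigma\pr_\sigma^*((f^m)^*H)^\sigma$. By Gauss's lemma and \eqref{eq:sigma}, we have $\hb_{A_m}\le eC_1$ on $\Pi$. Choose positive rationals $c_m$ with $c_m\lambda^m\to1$, and put $L_m=c_m(A_m+A_{-m})$. Then $\hb_{L_m}\to0$ uniformly on $\Pi$. By \eqref{eq:growth}, the classes of the $L_m$ on $\overline V$ converge to $3\sum_\sigma\pr_\sigma^*L^\sigma$. This class has positive volume, because $\mathcal I\ne\varnothing$ and $L$ is nef and big. The $L_m$ are ample on $\overline V$ and are bounded above by one ample class. So Definition \ref{def:small} is satisfied.

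\emph{Bounded forms.} Choose a finitely generated field $\C(M)\subset\F_0$ over which $V$ and the minimal polynomial of $\alpha$ are defined, and such that the point of $\mathcal T$ is defined over $\C(M)(\alpha)$. The Galois group of $\C(M)$ permutes the embeddings transitively and preserves $\mathcal I$. In particular every $\sigma$ belongs to the same number $b\ge1$ of the sets $I\in\mathcal I$. For a cusp form $s$ of weight $w$ with $s(X)\ne0$, put
\[
\eta_s=\bigotimes_{I\in\mathcal I}\ \Bigl(\bigwedge_{\sigma\in I}\pr_\sigma^*s(X^\sigma)\Bigr)\Big|_V .
\]
Each factor is the pullback of a nonzero $w$-canonical form under a dominant generically finite map. The order within a wedge product is irrelevant, since the $X^\sigma$ have even dimension. Thus $\eta_s$ is a nonzero regular $\nu$-canonical form with $\nu=w|\mathcal I|$, and it is defined over $\C(M)$.

On a general complex fiber $V_\tau$, the absolute value of the factor indexed by $I$, raised to the power $2/w$, has integral
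\[
\deg\Bigl(\overline V\to\prod_{\sigma\in I}X^\sigma\Bigr)\cdot\prod_{\sigma\in I}\int_{X^\sigma_\tau(\C)}|s(X_\tau^\sigma)|^{2/w}.
\]
This is bounded by \eqref{eq:cusp}. By H\"older's inequality, $\eta_s$ is a bounded form.

For two cusp forms $s,s'$ of weight $w$, we have
\[
r:=\eta_s/\eta_{s'}=N_{\K/\F_0}\bigl(s(X)/s'(X)\bigr)^b .
\]
Let $B_j$ be the smooth projective curve with function field $K_j$. The forms $s,s'$ define two hyperplanes in the target of the morphism $p(X_j)$ on $B_j$. Choose them very general over $\C$. Then, for every $j$, the pullbacks of the two hyperplanes are divisors on $B_j$ with disjoint images in $\PP^1$. So no cancellation occurs in the norm, and $h(r_j)=be\,h(p(X_j))$. By \eqref{eq:period} we get $\hb(r)>0$.

Theorem \ref{thm:jets} now says that $\nabla\Pi$ is not Zariski dense in $JV$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
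Periodic points have canonical height zero, so (a) follows from Proposition \ref{prop:count}. If $x\in X(K)\setminus Z_f$ is not periodic, one of the $N+1$ distinct points $x,fx,\dots,f^Nx$ has canonical height greater than $ch(X)$. By \eqref{eq:orbit} and \eqref{eq:lambda}, we obtain $\hh(x)\ge c\Delta^{-N}h(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We may assume that $k=\C$. A point of degree at most $d$ over $K$ is rational over the function field of a curve of gonality at most $d\gamma$. If it is periodic and lies off $Z_f$, its period is at most $N=N(\Delta,d\gamma)$. It is then an isolated fixed point of $f^{N!}$. The number of such points is bounded on the finite type parameter spaces $\mathcal T$.

For an Enriques surface, the K3 double cover and a lift of $f$ are defined over an extension of $K$ of bounded degree. The lift is loxodromic, and passing to the cover doubles $H\cdot f^*H$. The cover is nonisotrivial, since the automorphisms of a constant K3 surface, including the covering involution, are constant. Periodic points and periodic curves lift to periodic points and periodic curves. So the assertion follows from the K3 case.
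\end{proof}

\end{document}
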